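\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\BFT}{C_{\mathrm{BFT}}}

\title[A short way past the infinite barrier]
{A Short Way Past the Infinite Barrier in the $\frac13$--$\frac23$ Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aires, Chan, Pak and Panova recently showed that the bound
$\frac{5-\sqrt5}{10}$ of Brightwell, Felsner and Trotter for the balance
constant of finite posets can be raised by some $\varepsilon>0$.
We give a short proof whose only outside input is the Kahn--Saks
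log-concavity inequality. It yields the bound $\frac5{18}$, so one can take
$\varepsilon=0.0013$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

From 1995 to 2026, the best general bound in the $\frac13$--$\frac23$
conjecture was one that an infinite poset attains. Any argument that does
better has to notice that a finite poset comes to an end. The first such
argument appeared only recently, and it draws on much of the modern theory
of linear extensions. The purpose of this paper is to show that the tools
of 1984 suffice, together with one use of the pigeonhole principle.

\subsection{Background}
Let $P=(X,\prec)$ be a poset with $n$ elements. We write $x\parallel y$
when $x$ and $y$ are incomparable. A \emph{linear extension} of $P$ is an
order-preserving bijection $X\to\{1,\dots,n\}$. Throughout, $f$ is a
linear extension chosen uniformly at random.

\begin{conj}[$\frac13$--$\frac23$ conjecture \cite{Kis68,Fre76}]
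Every finite poset other than a chain has elements $x,y$ with
$\frac13\le\Pb[f(x)<f(y)]\le\frac23$.
\end{conj}

Linial \cite{Lin84} settled the case of width two, and the surveys
\cite{Bri99,CP25} describe many other cases. Kahn and Saks \cite{KS84}
gave the first bound valid for all posets, with $\frac3{11}$ in place
of~$\frac13$. Brightwell, Felsner and Trotter \cite{BFT95} raised this to
\[
\BFT\,:=\,\frac{5-\sqrt5}{10}\,\approx\,0.27639 .
\]
Their constant is attained by the \emph{infinite Fibonacci poset}, which has
elements $x_i$, $i\in\mathbb Z$, and relations $x_i\prec x_j$ for
$j\ge i+2$. This obstruction is called the \emph{infinite barrier}.

The barrier was broken by Aires, Chan, Pak and Panova
\cite[Thm~1.2]{ACPP26}, who proved the bound $\BFT+\varepsilon$ for a very
small, unspecified absolute constant $\varepsilon>0$. Their proof has three
parts. When every element is incomparable to boundedly many others, they
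prove a rigidity theorem for the triples analyzed in \cite{BFT95}. For large
width, they combine log-concave densities, the XYZ inequality \cite{She82},
the window estimates of \cite{AK25a} and Haqi's ideal inequality
\cite{Haq26}; see also Aires's proof of the Kahn--Saks conjecture
\cite{Air26}. The remaining posets are covered by a theorem of Aires and
Kahn \cite{AK25b}.

\subsection{Main result}
We prove their theorem with an explicit constant.

\begin{thm}[Main theorem]\label{thm:main}
Every finite poset other than a chain has elements $x,y$ with
\[
\frac5{18}\ <\ \Pb[f(x)<f(y)]\ <\ \frac{13}{18}\,.
\]
\end{thm}

Thus \cite[Thm~1.2]{ACPP26} holds with
$\varepsilon=\frac5{18}-\BFT=\frac{9\sqrt5-20}{90}>0.0013$.
The proof treats all posets at once. The only result it quotes is the
Kahn--Saks inequality (Theorem~\ref{thm:KS}). In particular, it uses no
correlation inequality and no result of \cite{BFT95} or \cite{ACPP26}.

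From now on, let $\theta:=\frac5{18}$. For an ordered pair $(x,y)$ of
distinct elements, put
\[
V:=f(y)-f(x),\qquad p:=\Pb[V<0],\qquad b:=\Pb[V=-1],\qquad e:=\Eb[V]-1 .
\]
We call $e$ the \emph{excess} of the pair. The pair is \emph{biased} if
$x\parallel y$ and $p\le\theta$. The \emph{surplus} and the \emph{charge}
of a biased pair are, respectively,
\[
s\,:=\,e-(\theta-p)\qquad\text{and}\qquad
\varphi\,:=\,\min\bigl\{s-\tfrac1{24},\ \tfrac s2\bigr\}.
\]
We write $e(x,y)$, $\varphi(x,y)$, and so on, when the pair has to be named.

A counterexample to Theorem~\ref{thm:main} can be listed so that every
consecutive pair is comparable or biased. Once a least and a greatest
element are adjoined, the excesses of these pairs add up to zero. We show
that the same sum is positive. This takes three propositions, one for each
way in which a biased pair can meet its neighbor in the list.

\subsection{Ladders}
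A \emph{ladder} is a sequence of distinct elements $x_1,\dots,x_{r+1}$,
where $r\ge1$, such that $(x_k,x_{k+1})$ is biased for $1\le k\le r$, and
$x_k\prec x_{k+2}$ for $1\le k<r$. Ladders are the parts of the list that
resemble the Fibonacci poset. The estimate of Kahn and Saks allows each
pair in a ladder to have excess as low as $-\frac1{36}$. The main new
observation is that these deficits do not accumulate.

\begin{prop}[Ladders]\label{prop:ladder}
Every ladder $x_1,\dots,x_{r+1}$ satisfies
\[
\sum_{k=1}^r e(x_k,x_{k+1})\ \ge\ \varphi(x_1,x_2)+\varphi(x_r,x_{r+1}).
\]
\end{prop}

The reason is that the elements of a ladder occupy distinct positions.
Other elements of $P$ that fall among them only help the count, so we need
no information about the rest of the poset.

\subsection{Ends of ladders}
A ladder in the list stops either at a comparable pair or at a three-element
antichain. In the first case, the comparable pair has an extra excess of at
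least~$b$, and this pays for the charge with something left over.

\begin{prop}[Ending at a comparable pair]\label{prop:comp}
Every biased pair satisfies $b+\varphi>0$.
\end{prop}

In the second case another ladder begins, and the two charges are considered
together.

\begin{prop}[Ending at an antichain]\label{prop:anti}
If $(x,y)$ and $(y,z)$ are biased and $x\parallel z$, then
$\varphi(x,y)+\varphi(y,z)\ge0$.
\end{prop}

\subsection{Paper structure}
Section~\ref{s:prelim} collects inequalities for one incomparable pair.
We prove Propositions~\ref{prop:comp}, \ref{prop:anti}
and~\ref{prop:ladder} in Sections~\ref{s:pairs}, \ref{s:anti}
and~\ref{s:ladder}, respectively, and we combine them in
Section~\ref{s:main}. Section~\ref{s:final} contains final remarks,
including the origins of the ideas we borrow.

\section{Preliminaries}\label{s:prelim}

We regard a linear extension as a word in the alphabet $X$. A \emph{factor}
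is a block of consecutive letters. Swapping two adjacent incomparable
letters gives another linear extension.

In this section we fix a pair $x\parallel y$, so that $p>0$. Write
$V^-:=\max\{-V,0\}$ and
\[
a_i:=\Pb[V=i],\quad b_i:=\Pb[V=-i]\quad(i\ge1),\qquad
m:=\Eb[V^-],\qquad L:=\Pb[V\ge4],\qquad t:=\frac bp\,.
\]
Let $c$ be the probability that $f$ has a factor $xuy$, where the letter $u$
is incomparable to both $x$ and~$y$.

\begin{thm}[Kahn--Saks inequality {\cite[Thm~2.5]{KS84}}]\label{thm:KS}
For all $i\ge2$, we have $a_i^2\ge a_{i-1}a_{i+1}$ and
$b_i^2\ge b_{i-1}b_{i+1}$.
\end{thm}

Apart from the term $c$, the next lemma is also due to Kahn and Saks.

\begin{lemma}[Swapping inequalities]\label{lem:swap}
The following hold.
\begin{itemize}
\item[\rm(i)] We have $a_1=b_1=b>0$. If $a_{i+1}>0$ then $a_i>0$, and if
$b_{i+1}>0$ then $b_i>0$.
\item[\rm(ii)] We have $a_2+b_2\le2b$.
\item[\rm(iii)] We have $a_2+c\le a_1+a_3$ and $c\le p-b$.
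\end{itemize}
\end{lemma}

\begin{proof}
Since $x\parallel y$, a letter lying between $x$ and $y$ is incomparable to
at least one of them.

(i) Take an extension with $V=i+1\ge2$. If some letter between $x$ and $y$
is incomparable to $x$, let $u$ be the leftmost one. The letters between
$x$ and $u$ are above $x$, hence incomparable to $u$, so we may move $u$ to
just before $x$. If there is no such letter, we may swap $y$ with the letter
before it. Either way we obtain $V=i$. The same argument applies to $(b_i)$,
so $p>0$ gives $b_1>0$. Swapping $x$ and $y$ gives $a_1=b_1$.

(ii) The following rules define an injection from $\{|V|=2\}$ to
$\{|V|=1\}$:
\[
xuy\mapsto\begin{cases}uxy&\text{if }u\parallel x,\\
yxu&\text{if }u\succ x,\end{cases}
\qquad\qquad
yux\mapsto\begin{cases}yxu&\text{if }u\parallel x,\\
uxy&\text{if }u\prec x.\end{cases}
\]

(iii) Let $A$ be the event that $f$ has a factor $uxy$ with $u\parallel x$,
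and let $B$ be the event that $f$ has a factor $xyv$ with $v\parallel y$.
The swaps $uxy\mapsto xuy$ and $xyv\mapsto xvy$ map $A$ and $B$ injectively
onto two events whose union is $\{V=2\}$ and whose intersection has
probability~$c$. The map $uxyv\mapsto xuvy$ is an injection from $A\cap B$
to $\{V=3\}$. Therefore
\[
a_2+c\,=\,\Pb[A]+\Pb[B]\,=\,\Pb[A\cup B]+\Pb[A\cap B]\,\le\,a_1+a_3 .
\]
Finally, $xuy\mapsto yux$ gives $c\le b_2\le p-b$.
\end{proof}

\begin{lemma}[Bounds for the mean]\label{lem:mean}
We have $m\le p/t$, and
\begin{align}
\Eb[V]\ &\ge\ \frac52-p\Bigl(\frac52+2t+\frac1t\Bigr)+\frac c2+L,
\label{eq:first}\\
\Eb[V]\ &\ge\ k-\frac{p\,(1+t)^k}{t}+\Pb[V>k]
\qquad\text{for every integer }k\ge1.\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:KS} and Lemma~\ref{lem:swap}(i), we have
$b_1b_{i+j-1}\le b_ib_j$ for all $i,j\ge1$. Summing over $i$ and $j$ gives
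$bm\le p^2$, that is, $m\le p/t$.

Since $a_1+a_2+a_3+L=1-p$, we have
\[
\Eb[V]+m\ \ge\ a_1+2a_2+3a_3+4L
\ =\ \tfrac52(1-p)-2a_1+\tfrac12(a_1-a_2+a_3)+\tfrac32L .
\]
Now \eqref{eq:first} follows from $a_1=pt$, $m\le p/t$ and
Lemma~\ref{lem:swap}(iii).

Summing $b_1b_{i+1}\le b_ib_2$ over $i$ gives $b(p-b)\le pb_2$, that is,
$b_2\ge(1-t)b$. By Lemma~\ref{lem:swap}(ii) we get $a_2\le(1+t)a_1$, and
log-concavity gives $a_i\le pt(1+t)^{i-1}$ for all $i\ge1$. Hence
$\Pb[V\le i]\le p(1+t)^i$ for all $i\ge0$, and
\[
\Eb[V]+m\ =\ \sum_{i\ge0}\Pb[V>i]\ \ge\ k-p\,\frac{(1+t)^k-1}{t}+\Pb[V>k].
\]
Together with $m\le p/t$, this proves \eqref{eq:second}.
\end{proof}

\section{Biased pairs}\label{s:pairs}

\subsection{The key estimate}
We keep the notation of Section~\ref{s:prelim}. Recall that
$s=\Eb[V]+p-1-\theta$, and note that $b\le p\le\theta$ for a biased pair.

\begin{lemma}[Surplus of a biased pair]\label{lem:key}
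Every biased pair with $s<\frac3{16}$ satisfies
\begin{equation}\label{eq:key}
s+\frac1{36}\ \ge\ \frac{c+\theta-b}{2}+L .
\end{equation}
\end{lemma}

\begin{proof}
Put $Y:=\Eb[V]+p+\frac12(b-c)-L$, so that \eqref{eq:key} reads
$Y\ge\frac{25}{18}$. In the first two cases below, the function in
parentheses is convex in $t$, and we bound it by its values at the endpoints.

If $\frac23\le t\le1$, then \eqref{eq:first} gives
\[
Y\ \ge\ \frac52-p\Bigl(\frac32+\frac{3t}2+\frac1t\Bigr)
\ \ge\ \frac52-4\theta\ =\ \frac{25}{18}\,.
\]

If $\frac12\le t\le\frac23$, then \eqref{eq:second} with $k=3$ and the bound
$c\le p(1-t)$ give
\[
Y\ \ge\ 3-p\Bigl(\frac52+2t+t^2+\frac1t\Bigr)
\ \ge\ 3-\frac{52}9\,\theta\ =\ \frac{25}{18}+\frac1{162}\,.
\]

It remains to rule out $t<\frac12$. In this case, choose an integer $j\ge2$
with $\frac1{j+1}\le t\le\frac1j$. The function $(1+t)^{j+2}/t$ increases
for $t\ge\frac1{j+1}$, and the sequence $(1+\frac1j)^{j+1}$ decreases. Thus
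\[
\frac{(1+t)^{j+2}}{t}\ \le\ (j+1)\Bigl(1+\frac1j\Bigr)^{j+1}
\ \le\ \frac{27}8\,(j+1).
\]
Taking $k=j+2$ in \eqref{eq:second}, we obtain
\[
s\ \ge\ j+1-\theta-p\Bigl(\frac{27}8(j+1)-1\Bigr)
\ \ge\ (j+1)\Bigl(1-\frac{27}8\,\theta\Bigr)\ =\ \frac{j+1}{16}
\ \ge\ \frac3{16}\,,
\]
contrary to the hypothesis.
\end{proof}

In particular, every biased pair satisfies
\begin{equation}\label{eq:floor}
s\ge-\tfrac1{36}\qquad\text{and}\qquad\varphi\ge-\tfrac5{72}\,.
\end{equation}

\begin{cor}\label{cor:tail}
Every biased pair with $s<0$ satisfies $m\le\theta+\frac1{24}$.
\end{cor}

\begin{proof}
By \eqref{eq:key} we have $b>\theta-\frac1{18}=\frac45\theta$, so
$t>\frac45$. By \eqref{eq:first} and $p\le\theta$,
\[
0\ >\ s\ \ge\ \frac32-\theta\Bigl(\frac52+2t+\frac1t\Bigr),
\qquad\text{and so}\qquad 2t+\frac1t\ >\ \frac{29}{10}\,.
\]
The convex function $2t+\frac1t$ is less than $\frac{29}{10}$ at $t=\frac45$
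and at $t=\frac78$. Hence $t>\frac78$, and
$m\le p/t\le\frac87\theta=\theta+\frac5{126}<\theta+\frac1{24}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:comp}}
If $s\ge\frac1{24}$, then $\varphi\ge0$, while $b>0$ by
Lemma~\ref{lem:swap}(i). If $s<\frac1{24}$, then \eqref{eq:key} gives
$b>\theta-2\bigl(\frac1{24}+\frac1{36}\bigr)=\frac5{36}$, while
$\varphi\ge-\frac5{72}$ by \eqref{eq:floor}. \qed

\section{Proof of Proposition~\ref{prop:anti}}\label{s:anti}

In this section $x,y,z$ are pairwise incomparable. Unprimed symbols refer to
the pair $(x,y)$, and primed symbols refer to $(y,z)$. For a word $\omega$,
let $[\omega]$ be the probability that $\omega$ is a factor of $f$, where
$*$ stands for an arbitrary letter. The six arrangements of $xyz$ have the
same probability $\tau:=[xyz]$. The factors $xzy$ and $yxz$ show that
\begin{equation}\label{eq:tau}
\tau\le c\qquad\text{and}\qquad\tau\le c'.
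\end{equation}

\begin{lemma}[Antichain inequality]\label{lem:anti}
Let $R:=\Pb[V\le-2]$ and $R':=\Pb[V'\le-2]$. Then
\[
b\ \le\ 2\tau+\frac{R+R'}2+L'.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the probability that $yx$ is a factor and $z$ comes before
it. If $z$ comes after the factor $yx$ with at least two letters in between,
then $V'\ge4$. Sorting by the position of $z$, we get
\begin{equation}\label{eq:split}
b\ =\ [yx]\ \le\ \sigma+\tau+[yx{*}z]+L'.
\end{equation}

With probability $2\sigma$, one of $xy$, $yx$ is a factor and $z$ comes
before it. On this event $V'\le-2$, unless $zyx$ is a factor. Hence
$\sigma\le\frac12(R'+\tau)$.

Next, consider a factor $yxuz$. If $u\parallel x$, change it to $yuxz$.
Otherwise $x\prec u$, which forces $u\parallel z$, and we change it to
$yxzu$. Both maps are injective, so $[yx{*}z]\le[y{*}xz]+\tau$. The factors
$yzx$, $y{*}xz$ and $y{*}zx$ define disjoint events on which $V\le-2$, and
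the last two are equally likely. Thus $\tau+2[y{*}xz]\le R$, which gives
$[yx{*}z]\le\frac12(R+\tau)$. Substituting the two bounds in
\eqref{eq:split} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:anti}]
Passing to the triple $(z,y,x)$ in the dual poset exchanges the laws of $V$
and $V'$, so we may assume $s\le s'$. If $s\ge\frac1{24}$, both charges are
nonnegative. Otherwise $s=\frac1{24}-d$ and $\varphi=-d$, where
$0<d\le\frac5{72}$ by \eqref{eq:floor}. We have to show that $\varphi'\ge d$.

If $s'\ge\frac3{16}$, then $\varphi'\ge\frac3{32}>\frac5{72}$, as required.
If not, both pairs satisfy \eqref{eq:key}. Note that $R\le\theta-b$ and
$R'\le\theta-b'$. Adding $\theta-b$ to both sides in Lemma~\ref{lem:anti},
and then using \eqref{eq:tau} and \eqref{eq:key}, we find
\[
\theta\ \le\ 3\cdot\frac{c+\theta-b}2+\Bigl(\frac{c'+\theta-b'}2+L'\Bigr)
\ \le\ 3s+s'+\frac19\,.
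\]
Hence $s'\ge\frac16-3s=\frac1{24}+3d$, and so $\varphi'\ge\frac32d\ge d$.
\end{proof}

\section{Proof of Proposition~\ref{prop:ladder}}\label{s:ladder}

In this section, the symbols $V_k$, $p_k$, $m_k$, $e_k$, $s_k$, $\varphi_k$
refer to the pair $(x_k,x_{k+1})$. Note that $e_k\ge s_k$ for all $k$.
For $r=1$, the proposition follows from $s_1\ge2\varphi_1$. For $r\ge2$, it
is enough to prove that
\begin{equation}\label{eq:ladder}
e_1+\dots+e_r\ \ge\ s_1+s_r-\tfrac1{12}\,.
\end{equation}
This is clear if $s_k\ge0$ for all $1<k<r$. Otherwise, let $i$ and $j$ be
the smallest and the largest index $k$ with $1<k<r$ and $s_k<0$.

Consider the random interval of positions $I$ with endpoints
\[
\min\{f(x_i),f(x_{i+1})\}=f(x_i)-V_i^-
\qquad\text{and}\qquad
\max\{f(x_j),f(x_{j+1})\}=f(x_{j+1})+V_j^- .
\]
Since $x_k\prec x_{k+2}$ throughout the ladder, the $j-i+2$ elements
$x_i,\dots,x_{j+1}$ all have their positions in $I$. If $V_{i-1}<0$, then
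$f(x_i)<f(x_{i-1})<f(x_{i+1})$, so $I$ also contains $f(x_{i-1})$.
If $V_{j+1}<0$, then $f(x_j)<f(x_{j+2})<f(x_{j+1})$, so $I$ also contains
$f(x_{j+2})$. As $f$ is injective, we conclude that
\[
1+V_i^-+V_j^-+\sum_{k=i}^jV_k\ =\ |I|\ \ge\
j-i+2+\mathbf 1[V_{i-1}<0]+\mathbf 1[V_{j+1}<0].
\]
Take expectations, and apply Corollary~\ref{cor:tail} to the pairs $i$
and $j$:
\[
\sum_{k=i}^je_k\ \ge\ p_{i-1}+p_{j+1}-m_i-m_j
\ \ge\ (p_{i-1}-\theta)+(p_{j+1}-\theta)-\tfrac1{12}\,.
\]
Now add the remaining excesses. Using $e_k+p_k-\theta=s_k$ for
$k\in\{i-1,j+1\}$, and $e_k\ge s_k$ for the other $k$, we obtain
\[
\sum_{k=1}^re_k\ \ge\ \sum_{k<i}s_k+\sum_{k>j}s_k-\tfrac1{12}\,.
\]
By the choice of $i$ and $j$, every $s_k$ on the right other than $s_1$ and
$s_r$ is nonnegative. This proves \eqref{eq:ladder}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}

\subsection{The majority order}
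Suppose that $P$ is a counterexample. We may assume that $P$ has a least and
a greatest element, because adjoining them does not affect the relative
order of the other elements. For distinct $x,y$, write $x\to y$ if
$\Pb[f(y)<f(x)]\le\theta$. By assumption, exactly one of $x\to y$ and
$y\to x$ holds. There is no cycle $x\to y\to z\to x$, since every linear
extension would violate one of its arrows, while $3\theta<1$. Thus $\to$ is
a total order, and it extends~$\prec$.

List the elements in this order as $v_1,\dots,v_n$, and let
$\pi_k:=(v_k,v_{k+1})$ for $1\le k<n$. Each $\pi_k$ is either biased or
\emph{comparable}, by which we mean $v_k\prec v_{k+1}$. Since $f(v_1)=1$ and
$f(v_n)=n$, we have
\begin{equation}\label{eq:zero}
\sum_{k=1}^{n-1}e(\pi_k)\ =\ 0 .
\end{equation}

Let $\pi_k$ be comparable. Then $e(\pi_k)$ is the expected number of letters
between $v_k$ and $v_{k+1}$. The element $v_{k-1}$ is such a letter whenever
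it immediately follows $v_k$, and so is $v_{k+2}$ whenever it immediately
precedes $v_{k+1}$. With the convention $b(\pi_0)=b(\pi_n)=0$, this gives
\begin{equation}\label{eq:comp}
e(\pi_k)\ \ge\ b(\pi_{k-1})+b(\pi_{k+1}).
\end{equation}

\subsection{Completion of the proof}
Cut the sequence $\pi_1,\dots,\pi_{n-1}$ between $\pi_k$ and $\pi_{k+1}$,
unless both pairs are biased and $v_k\prec v_{k+2}$. Each resulting piece is
a single comparable pair or consists of the pairs of a ladder. By
\eqref{eq:comp} and Proposition~\ref{prop:ladder}, the total excess of a
piece is at least a sum of two terms, one for each of its ends. We group
these terms by cuts, of which there are three kinds.

\begin{itemize}
\item[$\circ$] Between two comparable pairs, both terms are zero.
\item[$\circ$] Between a comparable pair and a biased pair $\pi$, in either
order, the terms add up to $b(\pi)+\varphi(\pi)$. This is positive by
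Proposition~\ref{prop:comp}.
\item[$\circ$] Between two biased pairs $\pi_k$ and $\pi_{k+1}$, the terms
add up to $\varphi(\pi_k)+\varphi(\pi_{k+1})$. Here $v_k\parallel v_{k+2}$,
so this is nonnegative by Proposition~\ref{prop:anti}.
\end{itemize}

The pairs $\pi_1$ and $\pi_{n-1}$ are comparable, so the terms at the two
ends of the whole sequence are zero. Since $P$ is not a chain, some $\pi_k$
is biased, and therefore some cut is of the second kind. It follows that
$\sum_k e(\pi_k)>0$, which contradicts \eqref{eq:zero}. \qed

\section{Final remarks}\label{s:final}

\subsection{}
The plan of adding up mean distances between consecutive elements is due to
Kahn and Saks \cite{KS84}. Lemma~\ref{lem:mean} is a version of their
optimization in which we keep the terms $c$ and~$L$. The transitivity of the
majority order is a standard observation, cf.~\cite{Bri99}.

Sorting consecutive triples by their order type is due to Brightwell,
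Felsner and Trotter \cite{BFT95}. Propositions~\ref{prop:comp},
\ref{prop:anti} and~\ref{prop:ladder} take the place of their Cases A--B,
C and~D, respectively. They also observed that an antichain triple forces
nonadjacent reversals \cite[Lem.~6.2]{BFT95}, and Lemma~\ref{lem:anti} is a
different inequality in the same spirit.

\subsection{}
The closest earlier work is \cite{ACPP26}, to which we owe two ideas. The
first is to follow the displacements $\Eb[f(v_k)]-k$, which are the partial
sums of our excesses. The second is that, in a nearly extremal
configuration, a reversed pair is usually adjacent; compare
Corollary~\ref{cor:tail} with \cite[Lem.~2.4]{ACPP26}. The argument in
\cite{ACPP26} then upgrades ``usually'' to ``always''. That step needs a
bound on the number of elements incomparable to a given one, and this is why
their other two cases arise. The count in Section~\ref{s:ladder} makes an
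error only at the two ends of a ladder, whatever its length, so the
approximate statement is enough.

\subsection{}
The infinite Fibonacci poset is a single ladder without ends, and all of its
excesses are zero. In a finite poset every ladder has to stop, and some
ladder stops at a comparable pair. This is where the proof separates the
finite from the infinite.

\subsection{}
An explicit improvement of $0.001$ over $\BFT$ was suggested as a goal in
\cite[\S7.4]{ACPP26}, and Theorem~\ref{thm:main} achieves it. We chose
$\frac5{18}$ because it keeps the arithmetic simple. Our estimates have
little room to spare, and they do not come close to $\frac13$.

\end{document}
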